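\documentclass[a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsthm,mathtools}
\usepackage[left=3cm, right=3cm]{geometry}
\usepackage{enumitem}
\setenumerate[0]{label={(\roman*)}}
\usepackage{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\mc}{\mathcal}
\newcommand{\mf}{\mathfrak}
\newcommand{\n}{\nabla}
\newcommand{\pd}{\partial}
\renewcommand{\phi}{\varphi}
\renewcommand{\ge}{\geqslant}
\renewcommand{\le}{\leqslant}
\renewcommand{\bar}{\overline}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diam}{\operatorname{diam}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
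\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\title[Hermitian comparison theorems without torsion bounds]{Yau's dimension estimate and the Bonnet--Myers theorem\\ on complete Hermitian manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We study complete Hermitian manifolds whose Chern connection has non-negative bisectional curvature. No assumption is made on the torsion. We prove that the holomorphic functions of growth order at most $d$ span a space no larger than on $\C^n$, and that equality for one positive integer $d$ characterizes flat $\C^n$. This solves Yau's dimension problem in the Hermitian setting. We also prove a Hermitian Bonnet--Myers theorem: if the bisectional curvature has a positive lower bound, then the manifold is compact, and hence is a projective space. The proofs use flows of local holomorphic vector fields, with induced metrics as a model case.
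\end{abstract}
\maketitle

\section{Introduction}\label{sec:intro}

A lower curvature bound controls the size of a complete K\"ahler manifold and the supply of holomorphic functions on it. Let $\mc O_d(M)$ be the space of holomorphic functions growing at most like the $d$-th power of the distance. Yau~\cite{yau} asked whether non-negative bisectional curvature on an $n$-dimensional $M$ implies
\begin{equation}\label{eq:yau}
\dim\mc O_d(M)\le\dim\mc O_d(\C^n).
\end{equation}
For K\"ahler metrics this was proved, together with the rigidity of the equality case, by Ni~\cite{ni} under maximal volume growth and by Chen, Fu, Yin and Zhu~\cite{cfyz} in general. Liu~\cite{liu} deduced it from a three circle theorem, which needs only non-negative holomorphic sectional curvature. When the curvature has a positive lower bound, $M$ is compact by the K\"ahler versions of the Bonnet--Myers theorem~\cite{tsu,li-wa}. All these results, like the recent preprint~\cite{oa} on Yau's uniformization conjecture, assume that the metric is K\"ahler.

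The bisectional curvature is defined for any Hermitian metric by means of the Chern connection, and its non-negativity is known as \emph{Griffiths non-negativity}. Outside the K\"ahler world this condition admits many new examples, among them all complex homogeneous manifolds. This leads to two basic questions.
\begin{enumerate}
\item Does~\eqref{eq:yau} hold on every complete Hermitian manifold of Griffiths non-negative curvature? Is it at least true that bounded holomorphic functions are constant?
\item Is a complete Hermitian manifold compact if its bisectional curvature has a positive lower bound?
\end{enumerate}
To our knowledge both questions have been open. The obstacle is the torsion, which enters the second variation of length and is not controlled by the curvature. The comparison theorems of Chen--Yang~\cite{ch-ya} and Tosatti~\cite{to} assume bounded torsion. The closest earlier work is that of Yu and Zhang~\cite{yu-zh}, who extend Liu's theorems to almost Hermitian manifolds. Their hypothesis, written in terms of the Chern connection, asks the holomorphic sectional curvature to dominate a quadratic torsion term. Yang~\cite{ya} obtains theorems of Myers type from conditions on a different connection, that of Strominger and Bismut. The obstacle is a real one: under the hypothesis of (i) the volume of balls can grow arbitrarily fast (Example~\ref{ex:warped}).

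In this paper we answer both questions affirmatively. A model case comes from the work of Ustinovskiy~\cite{us-17} on the Hermitian curvature flow. He considers \emph{induced metrics}, whose inverse is a sum of squares of holomorphic vector fields,
\begin{equation}\label{eq:induced}
g^{-1}=\sum_\alpha s_\alpha\otimes\bar{s_\alpha}.
\end{equation}
He shows that the curvature and torsion terms of the flow combine into the Lie brackets $[s_\alpha,s_\beta]$, and he obtains growth estimates by bounding the form~\eqref{eq:induced} from below by forms of small rank. We use holomorphic vector fields to study the distance function. The inverse of any Griffiths non-negative metric dominates, to second order at a given point, the square of a holomorphic vector field with a prescribed unit value. The torsion is the bracket of such fields. So instead of estimating the torsion we integrate the fields, allowing complex speeds. This produces holomorphic families of paths whose lengths are controlled by the curvature alone (Proposition~\ref{prop:variation}).

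The first consequence is that for any plurisubharmonic function $u$ on a complete manifold of Griffiths non-negative curvature the function
\[
(x,\tau)\longmapsto\max\{u(p)\ |\ \dist(x,p)\le|e^{\tau}|\}
\]
is plurisubharmonic on $M\times\C$ (Theorem~\ref{thm:psh}). This contains the three circle and Liouville theorems, and its local version characterizes Griffiths non-negativity. In Section~\ref{sec:growth} we deduce~\eqref{eq:yau} and show that equality for one positive integer $d$ forces $M$ to be flat $\C^n$ (Theorem~\ref{thm:dimension}). Yau's companion question on the finite generation of the ring $\bigcup_d\mc O_d(M)$, settled for K\"ahler metrics in~\cite{liu-fg}, is not addressed here.

Question (ii) is treated in Section~\ref{sec:myers}. We prove that a lower bound $c>0$ for the bisectional curvature implies
\[
\diam M\le\frac{n\pi}{\sqrt{2c}},
\]
so that $M$ is biholomorphic to $\mathbb P^n$ by Mori's theorem (Theorem~\ref{thm:myers} and Corollary~\ref{cor:frankel}). We do not know whether the factor $n$ is necessary.

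\section{Griffiths curvature and plurisubharmonic functions}\label{sec:notation}

This section collects our conventions. Throughout, $(M,g)$ is a connected complex manifold of dimension $n\ge1$ with a smooth Hermitian metric. We identify real tangent vectors with $(1,0)$-vectors and put $|\xi|^2=g(\xi,\bar\xi)=g_{i\bar j}\xi^i\bar{\xi^j}$. Thus a path $z(t)$ has length $\int|\dot z|\,dt$, and the Riemannian scalar product is $\Re g(\xi,\bar\eta)$. We write $B(x,r)$ for the \emph{closed} ball. If $g$ is complete, balls are compact and any two points are joined by a minimizing Levi-Civita geodesic.

Let $\n$ be the Chern connection. Its torsion $T$ and curvature $\Omega$ have components
\begin{equation}\label{eq:chern}
T_{ij\bar l}=\pd_ig_{j\bar l}-\pd_jg_{i\bar l},\qquad
\Omega_{i\bar jk\bar l}=-\pd_i\pd_{\bar j}g_{k\bar l}+g^{p\bar q}\,\pd_ig_{k\bar q}\,\pd_{\bar j}g_{p\bar l}.
\end{equation}
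The metric is K\"ahler if and only if $T=0$. For $n=1$ and a unit vector $\eta$ the Gauss curvature equals $2\Omega(\eta,\bar\eta,\eta,\bar\eta)$.

\begin{definition}
The curvature of $g$ is \emph{Griffiths non-negative} if $\Omega(\xi,\bar\xi,\eta,\bar\eta)\ge0$ for all $x\in M$ and all $\xi,\eta\in T_x^{1,0}M$.
\end{definition}

For a holomorphic function $f$ define the vector field $\eta$ by $df=g(\cdot,\bar\eta)$. The Bochner formula for the holomorphic section $df$ of the cotangent bundle reads
\begin{equation}\label{eq:bochner}
\xi^i\bar{\xi^j}\,\pd_i\pd_{\bar j}|df|^2=|\n_\xi df|^2+\Omega(\xi,\bar\xi,\eta,\bar\eta).
\end{equation}

We abbreviate `plurisubharmonic' to \emph{psh} and use the following standard criterion, see~\cite[\S1]{egz}.

\begin{proposition}\label{prop:viscosity}
A real-valued upper semicontinuous function $U$ on a complex manifold is psh if and only if the following holds. Whenever $\chi$ is a $C^2$ function with $\chi\ge U$ near a point $q$ and $\chi(q)=U(q)$, the Levi form of $\chi$ at $q$ is non-negative.
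\end{proposition}

\begin{example}\label{ex:warped}
Let $\phi$ be any smooth subharmonic function on $\C$ and equip $\C^2$ with the metric
\[
g=|dz^1|^2+e^{-\phi(z^1)}|dz^2|^2.
\]
Along a path of finite length $z^1$ stays bounded, and then so does $z^2$. Hence $g$ is complete. By~\eqref{eq:chern},
\[
\Omega(\xi,\bar\xi,\eta,\bar\eta)=\phi_{1\bar1}e^{-\phi}|\xi^1|^2|\eta^2|^2\ge0,\qquad T(\pd_1,\pd_2)=-\phi_1\pd_2.
\]
Let $m$ be the maximum of $\phi$ on $\{|z^1|\le r\}$. Going to a maximum point, moving in the $z^2$ direction and returning, we see that $B(0,2r+2)$ contains $\{|z^1|\le1,\ |z^2|\le e^{m/2}\}$. So its volume is at least a constant multiple of $e^m$. Thus the torsion and the volume can grow arbitrarily fast, even when $\phi$ is harmonic and $\Omega=0$.
\end{example}

\section{Complex rescaling of paths for induced metrics}\label{sec:induced}

We first explain the argument in the setting of~\cite{us-17}, where it has no error terms. This section serves as a model and is not used in the later proofs.

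\begin{definition}[\cite{us-17}]
Let $M=G/H$ be a complex homogeneous manifold and let $s_1,\dots,s_m$ be the holomorphic vector fields given by a basis of the Lie algebra $\mf g$. The corresponding \emph{induced metric} is defined by~\eqref{eq:induced}. Equivalently,
\[
|\eta|=\min\Bigl\{|v|\ \Big|\ v\in\C^m,\ \eta=\sum v^\alpha s_\alpha(x)\Bigr\},\qquad\eta\in T^{1,0}_xM.
\]
\end{definition}

Take a continuous function $v\colon[0,1]\to\C^m$ with $|v|\le1$ and a number $\zeta\in\C$. The equation
\begin{equation}\label{eq:model}
\dot\gamma(t)=\zeta\sum_\alpha v^\alpha(t)\,s_\alpha(\gamma(t))
\end{equation}
can be solved in $G$, without reference to $H$. Its time one map is the action of an element $b_v(\zeta)\in G$ which depends holomorphically on $\zeta$. Solutions of~\eqref{eq:model} have length at most $|\zeta|$. Conversely, every smooth path on $[0,1]$ of constant speed at most $|\zeta|$ solves~\eqref{eq:model} for some $v$. Therefore
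\[
\max_{B(x,|\zeta|)}u=\sup_v\,u\bigl(b_v(\zeta)x\bigr).
\]
If $u$ is psh, the left-hand side is an upper semicontinuous supremum of psh functions of $(x,\zeta)$, so it is psh. The brackets $[s_\alpha,s_\beta]$ influence where a solution of~\eqref{eq:model} ends, but they do not enter the bound for its length. Note also that at each moment $t$ only one vector field is used.

\section{Osculating vector fields and holomorphic variations}\label{sec:variation}

Now let $g$ be an arbitrary Hermitian metric. The fields of Section~\ref{sec:induced} have a local substitute. It comes from the usual normal frame of a Hermitian bundle, and we include the construction because we need its dependence on parameters.

\begin{lemma}\label{lm:osculating}
Fix a holomorphic chart. For a point $x$ in it and a unit vector $\eta\in T^{1,0}_xM$ there is a holomorphic vector field $s$ near $x$, depending smoothly on $(x,\eta)$, such that $s(x)=\eta$, $\n s(x)=0$ and
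\begin{equation}\label{eq:osculating}
|s|^2(x+z)=1-\Omega_x(z,\bar z,\eta,\bar\eta)+O(|z|^3).
\end{equation}
The size of the domain of $s$ and the error term are locally uniform in $(x,\eta)$.
\end{lemma}

\begin{proof}
Write vectors as rows and let $K(z)=(g_{k\bar l}(x+z))$, so that $|s|^2=sKs^*$. Taylor's formula gives
\[
K(z)=K_0+A_1+A_2+A_1^*+A_2^*+C+O(|z|^3),
\]
where $A_1=z^i\pd_iK(0)$, $A_2=\frac12z^iz^j\pd_i\pd_jK(0)$ and $C=z^i\bar{z^j}\pd_i\pd_{\bar j}K(0)$. For the holomorphic matrix $A=K_0+A_1+A_2$ we get
\[
K(z)=AK_0^{-1}A^*-\bigl(A_1K_0^{-1}A_1^*-C\bigr)+O(|z|^3).
\]
By~\eqref{eq:chern} the expression in parentheses is the matrix of $\Omega_x(z,\bar z,\cdot,\cdot)$. Hence $s=\eta K_0A^{-1}$ satisfies~\eqref{eq:osculating}. Since $K$ and $A$ have the same value and the same holomorphic first derivatives at $z=0$, we have $\pd_i(sK)=0$ there. This means $\n s(x)=0$. The dependence on $(x,\eta)$ is clear from the formula for $s$.
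\end{proof}

We call $s$ an \emph{osculating field} of $\eta$. The inequality $|s|\le1$ is equivalent to $s\otimes\bar s\le g^{-1}$. So for a Griffiths non-negative metric the induced form $s\otimes\bar s$ touches $g^{-1}$ from below, up to an error of third order.

\begin{proposition}\label{prop:variation}
Let $\gamma\colon[0,L]\to M$ be a smooth path of unit speed and let $\mc A$ be a finite-dimensional complex vector space of smooth functions $[0,L]\to\C$. Identify a neighborhood of $\gamma(0)$ with a neighborhood of $0\in\C^n$ by a holomorphic chart. Then for $\lambda=(y,a)$ near $0\in\C^n\times\mc A$ there is a piecewise smooth family of paths $\gamma_\lambda\colon[0,L]\to M$ such that
\begin{enumerate}
\item $\gamma_0=\gamma$ and $\gamma_\lambda(0)=y$;
\item for every $t$ the map $\lambda\mapsto\gamma_\lambda(t)$ is holomorphic;
\item if $w_\lambda(t)\in T^{1,0}_{\gamma(t)}M$ is the differential of this map at $0$ applied to $\lambda$, then uniformly in $t$
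\begin{equation}\label{eq:speed}
|\dot\gamma_\lambda(t)|=|1+a(t)|\Bigl(1-\tfrac12\Omega\bigl(w_\lambda,\bar{w_\lambda},\dot\gamma,\bar{\dot\gamma}\bigr)+O(|\lambda|^3)\Bigr).
\end{equation}
\end{enumerate}
\end{proposition}

\begin{proof}
Divide $[0,L]$ into finitely many closed intervals, each mapped by $\gamma$ into a chart. On each of them let $s_t$ be the osculating field of $\dot\gamma(t)$ in this chart. It is smooth in $t$ and holomorphic on a coordinate ball of fixed radius about $\gamma(t)$. Solve, on one interval after another, the equation
\begin{equation}\label{eq:ODE}
\begin{cases}
\dot\gamma_\lambda(t)=(1+a(t))\,s_t(\gamma_\lambda(t)),\\
\gamma_\lambda(0)=y.
\end{cases}
\end{equation}
For $\lambda=0$ the solution is $\gamma$. Hence for small $\lambda$ the solution exists on $[0,L]$. It is holomorphic in $\lambda$, because the right-hand side is holomorphic in the position and in $a$. In each chart $\gamma_\lambda(t)=\gamma(t)+w_\lambda(t)+O(|\lambda|^2)$ uniformly in $t$. Substituting this into~\eqref{eq:osculating} and taking the square root we get~\eqref{eq:speed}.
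\end{proof}

\begin{remark}
Two osculating fields at $x$ satisfy $T(s,s')=-[s,s']$ at $x$, and the linearization of~\eqref{eq:ODE} is
\[
\n_{\dot\gamma}w_\lambda=T(\dot\gamma,w_\lambda)+a\dot\gamma.
\]
For $a=0$ this is the torsion-twisted parallel transport of~\cite{us-16}. It is not unitary, and we have no upper bound for $|w_\lambda|$ in terms of the curvature. None will be needed, since for a Griffiths non-negative metric $w_\lambda$ enters~\eqref{eq:speed} with a favorable sign.
\end{remark}

\section{Maxima of plurisubharmonic functions over balls}\label{sec:psh}

Throughout this section $(M,g)$ is complete and has Griffiths non-negative curvature. Take points $x,p$ with $\dist(x,p)=r>0$ and apply Proposition~\ref{prop:variation} to a minimizing geodesic from $x$ to $p$, with the constant function $a=e^\sigma-1$. The endpoint of the resulting path is a holomorphic map $E(y,\sigma)$, defined near $0\in\C^n\times\C$. Here $y$ is a coordinate centered at $x$. By~\eqref{eq:speed} there is a constant $C$ such that
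\begin{equation}\label{eq:endpoint}
E(0,0)=p,\qquad \dist\bigl(y,E(y,\sigma)\bigr)\le r\exp\bigl(\Re\sigma+C|(y,\sigma)|^3\bigr).
\end{equation}

\begin{theorem}\label{thm:psh}
Let $(M,g)$ be a complete Hermitian manifold of Griffiths non-negative curvature and let $u\not\equiv-\infty$ be psh on $M$. Then
\[
U(x,\tau):=\max_{B(x,|e^\tau|)}u
\]
is psh on $M\times\C$.
\end{theorem}

\begin{proof}
The function $U$ is finite, since $u$ is not identically $-\infty$ on any open set. It is upper semicontinuous, since $u$ is and balls are compact. We verify the criterion of Proposition~\ref{prop:viscosity}. Let $\chi\ge U$ be a $C^2$ function near $(x,\tau)$ with equality at this point. Put $r=|e^\tau|$ and choose $p\in B(x,r)$ with $u(p)=U(x,\tau)$.

If $\dist(x,p)<r$, then $p$ lies in all nearby balls. So $\chi\ge u(p)$ near $(x,\tau)$. Thus $\chi$ has a local minimum at $(x,\tau)$ and its Levi form is non-negative.

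If $\dist(x,p)=r$, then~\eqref{eq:endpoint} gives
\[
u\bigl(E(y,\sigma)\bigr)\le U\bigl(y,\tau+\sigma+C|(y,\sigma)|^3\bigr)\le\chi(y,\tau+\sigma)+O\bigl(|(y,\sigma)|^3\bigr).
\]
The left-hand side is psh in $(y,\sigma)$ and equals $\chi(x,\tau)$ at the origin. Fix $X\in\C^n\times\C$ and average over the circle $(y,\sigma)=\zeta X$, $|\zeta|=\epsilon$. The sub-mean value inequality yields
\[
\chi(x,\tau)\le\chi(x,\tau)+\epsilon^2\,\chi_{i\bar j}X^i\bar{X^j}+o(\epsilon^2).
\]
Hence the Levi form is non-negative in this case too.
\end{proof}

\begin{corollary}[Three circle and Liouville theorems]\label{cor:three}
In the setting of Theorem~\ref{thm:psh} fix $x\in M$ and put $m(r)=\max_{B(x,r)}u$. Then $m$ is a convex function of $\log r$. If $\liminf_{r\to\infty}m(r)/\log r\le0$, then $u$ is constant. In particular, bounded holomorphic functions on $M$ are constant.
\end{corollary}

\begin{proof}
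The subharmonic function $U(x,\cdot)$ depends only on $\Re\tau$, so it is convex. A non-decreasing convex function on $\R$ with non-positive slope at $+\infty$ is constant. In this case $u$ attains its supremum on $M$, and the maximum principle applies.
\end{proof}

\begin{remark}
On $\C^n$ Theorem~\ref{thm:psh} is classical and underlies Kiselman's work~\cite{ki}. Demailly~\cite{de} obtained a related statement on Hermitian manifolds, for averages over small radii and with an error in the Levi form. For K\"ahler metrics the Liouville statement is due to Ni and Tam~\cite{ni-ta} and the three circle theorem to Liu~\cite{liu}.
\end{remark}

\begin{remark}
The curvature assumption is the exact one. The proof shows that if $u$ is psh only on an open set $W$, then $U$ is psh on the set of those $(x,\tau)$ for which $B(x,|e^\tau|)\subset W$. Suppose conversely that a metric has this local property, and take $u=\Re f$ with $f$ holomorphic. As $r\to0$ the psh functions $(U(\cdot,\log r)-u)/r$ converge locally uniformly to $|df|$, so $|df|^2$ is psh. Given $\xi\ne0$ and $\eta$ at a point, we can choose the 2-jet of $f$ so that $df=g(\cdot,\bar\eta)$ and $\n_\xi df=0$ there. Then~\eqref{eq:bochner} gives $\Omega(\xi,\bar\xi,\eta,\bar\eta)\ge0$.
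\end{remark}

\section{Holomorphic functions of polynomial growth}\label{sec:growth}

\begin{definition}
For $d\ge0$ we denote by $\mc O_d(M)$ the space of holomorphic functions $f$ such that $|f|\le C(1+\dist(x,\cdot))^d$ for some $C$. It does not depend on the point $x$.
\end{definition}

The equality case of~\eqref{eq:yau} requires one local computation, which shows that both curvature and torsion shorten distances along a suitable holomorphic disc. Related necessary conditions for the three circle property are discussed in~\cite{liu,yu-zh}.

\begin{lemma}\label{lm:short}
Let $\eta\in T^{1,0}_xM$ be a unit vector on a Hermitian manifold and let $\beta=g(T(\eta,\cdot),\bar\eta)$. There are holomorphic coordinates centered at $x$, with $g_{i\bar j}(0)=\delta_{ij}$ and $\pd_1=\eta$ at $x$, in which
\[
\dist\bigl(x,(\zeta,0,\dots,0)\bigr)^2\le|\zeta|^2-\kappa|\zeta|^4+O(|\zeta|^5),\qquad
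\kappa=\tfrac13\Omega(\eta,\bar\eta,\eta,\bar\eta)+\tfrac1{12}|\beta|^2.
\]
\end{lemma}

\begin{proof}
Choose coordinates in which an osculating field of $\eta$ equals $\pd_1$ and $g_{i\bar j}(0)=\delta_{ij}$. Lemma~\ref{lm:osculating} says that
\[
g_{1\bar1}=1-\Omega(z,\bar z,\eta,\bar\eta)+O(|z|^3),\qquad\pd_ig_{1\bar j}(0)=0\quad\text{for all }i,j.
\]
Consequently $\pd_{\bar i}g_{j\bar1}(0)=0$, and $\pd_1g_{j\bar1}(0)=\beta_j$ by~\eqref{eq:chern}. Note that $\beta_1=0$. Join $x$ to $(\zeta,0,\dots,0)$ by the path
\[
z^1=t\zeta,\qquad z^j=\tfrac12t(1-t)|\zeta|^2\,\bar{\beta_j}\quad(j\ge2),\qquad t\in[0,1].
\]
Along this path $g_{j\bar1}=t\zeta\beta_j+O(|\zeta|^2)$ for $j\ge2$. Therefore
\[
|\dot z|^2=|\zeta|^2+|\zeta|^4\Bigl(-t^2\Omega(\eta,\bar\eta,\eta,\bar\eta)+t(1-2t)|\beta|^2+\tfrac14(1-2t)^2|\beta|^2\Bigr)+O(|\zeta|^5).
\]
The expression in large parentheses has integral $-\kappa$ over $[0,1]$. It remains to use that the squared length is at most $\int_0^1|\dot z|^2dt$.
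\end{proof}

\begin{theorem}\label{thm:dimension}
Let $(M,g)$ be a complete Hermitian manifold of dimension $n$ with Griffiths non-negative curvature. Then a non-zero function in $\mc O_d(M)$ vanishes to order at most $d$ at every point, and
\[
\dim\mc O_d(M)\le\binom{n+\lfloor d\rfloor}{n}=\dim\mc O_d(\C^n).
\]
Equality holds for some positive integer $d$ if and only if $(M,g)$ is holomorphically isometric to flat $\C^n$.
\end{theorem}

\begin{proof}
The inequality follows from convexity, as in~\cite{liu}. Let $f\in\mc O_d(M)$ be non-zero, with vanishing order $k$ at $x$. By Corollary~\ref{cor:three} the function
\[
\psi(t)=\log\max_{B(x,e^t)}|f|
\]
is convex. We have $\psi(t)=kt+O(1)$ as $t\to-\infty$ and $\psi(t)\le dt+O(1)$ as $t\to+\infty$. Hence $k\le d$. So the map sending $f\in\mc O_d(M)$ to its $\lfloor d\rfloor$-jet at $x$ is injective, and the bound follows.

Assume that equality holds for an integer $d\ge1$. Then the jet map is bijective at every point. Fix $x$ and a unit vector $\eta$ at $x$, take the coordinates of Lemma~\ref{lm:short}, and let $f\in\mc O_d(M)$ have the $d$-jet of $(z^1)^d$. The convex function $\psi(t)-dt$ tends to $0$ as $t\to-\infty$ and is bounded above. So it vanishes identically, and
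\[
|f|\le\dist(x,\cdot)^d\quad\text{on }M.
\]
The function $F(\zeta)=\zeta^{-d}f(\zeta,0,\dots,0)$ is holomorphic near $0$ and $F(0)=1$. By Lemma~\ref{lm:short},
\[
|F(\zeta)|^{2/d}\le1-\kappa|\zeta|^2+O(|\zeta|^3).
\]
The maximum principle forces $\kappa\le0$. Both summands of $\kappa$ are non-negative, so for all vectors $\xi,\eta$ at all points
\[
\Omega(\eta,\bar\eta,\eta,\bar\eta)=0,\qquad g(T(\eta,\xi),\bar\eta)=0.
\]
For fixed $\xi$, polarization of the second identity shows that the complex linear map $T(\cdot,\xi)$ is zero. Thus $g$ is K\"ahler. Its holomorphic sectional curvature vanishes, so it is flat, and the universal cover of $M$ is $\C^n$.

Functions in $\mc O_d(M)$ lift to polynomials of degree at most $d$. By the equality of dimensions every such polynomial is a lift. In particular the linear coordinates are invariant under deck transformations, so $M=\C^n$. The converse is clear.
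\end{proof}

For $d=1$ the intermediate values of the dimension also have a geometric meaning.

\begin{corollary}\label{cor:linear}
In the setting of Theorem~\ref{thm:dimension} suppose that $\dim\mc O_1(M)=k+1$. Then $M$ is biholomorphic to a product $\C^k\times N$, in such a way that the projection to flat $\C^k$ is a Riemannian submersion.
\end{corollary}

\begin{proof}
Let $f$ be a non-constant holomorphic function with $|f|\le C(1+\dist(x_0,\cdot))$. For any $x$, Corollary~\ref{cor:three} shows that $r^{-1}\max_{B(x,r)}|f-f(x)|$ is non-decreasing in $r$. Comparing its limits at $0$ and at $\infty$ we get $|df|(x)\le C$. By~\eqref{eq:bochner} the bounded function $|df|^2$ is psh, so it is constant, and then~\eqref{eq:bochner} gives $\n df=0$.

Hence $\mc O_1(M)$ has a basis $1,f_1,\dots,f_k$ whose differentials $df_i$ are everywhere orthonormal. The vector fields $\eta_i$ with $df_i=g(\cdot,\bar{\eta_i})$ are parallel, hence holomorphic. They have unit length, so their flows $\Phi_i^\zeta$ exist for all $\zeta\in\C$. Let $N=\{f_1=\dots=f_k=0\}$. Since $df_i(\eta_j)=\delta_{ij}$, the map $(\zeta,y)\mapsto\Phi_1^{\zeta_1}\circ\dots\circ\Phi_k^{\zeta_k}(y)$ is a biholomorphism $\C^k\times N\to M$ which turns $(f_1,\dots,f_k)$ into the projection.
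\end{proof}

\begin{example}[Heisenberg group]
Equip $\C^3$ with the metric induced by the fields $\pd_1$, $\pd_2+z^1\pd_3$, $\pd_3$. It is complete and $\Omega=0$. On $B(0,r)$ we have $|z^1|,|z^2|\le r$ and $|z^3|\le r+r^2$. Conversely, the polydisc with radii $(r,r,r^2)$ lies in $B(0,Cr)$ for a constant $C$. By the Cauchy estimates $\mc O_d$ is spanned by the monomials $(z^1)^i(z^2)^j(z^3)^l$ with $i+j+2l\le d$. Here $k=2$, and the horizontal distribution of the submersion $(z^1,z^2)$ is not integrable. So the splitting in Corollary~\ref{cor:linear} need not be isometric.
\end{example}

\section{Diameter of positively curved Hermitian manifolds}\label{sec:myers}

We now use Proposition~\ref{prop:variation} with non-constant functions $a$. The component of $w_\lambda$ along a geodesic can be computed exactly, whatever the torsion is. The other $n-1$ components cannot, but we can make them vanish at the endpoint by imposing $n-1$ linear conditions on $a$.

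\begin{proposition}\label{prop:index}
Let $\gamma\colon[0,L']\to M$ be a minimizing geodesic of unit speed in a complete Hermitian manifold, and let $0<L<L'$. Assume that for a continuous function $c(t)$ and all vectors $\xi$ along $\gamma$
\[
\Omega(\xi,\bar\xi,\dot\gamma,\bar{\dot\gamma})\ge c(t)\,|g(\xi,\bar{\dot\gamma})|^2.
\]
Then every $n$-dimensional complex vector space $\mc V$ of smooth functions $[0,L]\to\C$ vanishing at both endpoints contains a function $\phi\ne0$ such that
\[
\int_0^L|\dot\phi|^2dt\ge2\int_0^Lc\,|\phi|^2dt.
\]
\end{proposition}

\begin{proof}
Apply Proposition~\ref{prop:variation} to $\gamma|_{[0,L]}$ with $\mc A=\{\dot\phi\ |\ \phi\in\mc V\}$. We keep the initial point fixed and write $\gamma_a$, $w_a$ for $\gamma_{(0,a)}$, $w_{(0,a)}$. We claim that for $a=\dot\phi$
\begin{equation}\label{eq:radial}
g\bigl(w_a(t),\bar{\dot\gamma(t)}\bigr)=\phi(t).
\end{equation}
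To see this, differentiate the length of $\gamma_{\epsilon a}|_{[0,t]}$ with respect to real $\epsilon$ at $\epsilon=0$. Since $\gamma$ is a geodesic, the first variation formula gives $\Re g(w_a(t),\bar{\dot\gamma(t)})$. Formula~\eqref{eq:speed} gives $\Re\int_0^ta=\Re\phi(t)$. Both sides of~\eqref{eq:radial} are complex linear in $\phi$, so the claim follows.

In particular, the linear map $\phi\mapsto w_{\dot\phi}(L)$ sends $\mc V$ to the Hermitian orthogonal complement of $\dot\gamma(L)$, which has dimension $n-1$. Choose $\phi\ne0$ in its kernel and put $a=\dot\phi$. The holomorphic curve $\zeta\mapsto\gamma_{\zeta a}(L)$ then has zero derivative at $\zeta=0$. The function $\dist(\gamma(0),\cdot)$ is smooth near $\gamma(L)$, because $\gamma$ minimizes beyond $L$. Hence for some $b\in\C$
\begin{equation}\label{eq:lower}
\int_0^L|\dot\gamma_{\zeta a}|\,dt\ge\dist\bigl(\gamma(0),\gamma_{\zeta a}(L)\bigr)=L+\Re(b\zeta^2)+O(|\zeta|^3).
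\end{equation}

Average this inequality over the circle $|\zeta|=\epsilon$. The mean of the right-hand side is $L+O(\epsilon^3)$. The mean of $|1+\zeta a|$ is $1+\frac14\epsilon^2|a|^2+O(\epsilon^3)$, and $w_{\zeta a}=\zeta w_a$. So by~\eqref{eq:speed} the mean of the left-hand side is
\[
L+\epsilon^2\int_0^L\Bigl(\tfrac14|a|^2-\tfrac12\Omega\bigl(w_a,\bar{w_a},\dot\gamma,\bar{\dot\gamma}\bigr)\Bigr)dt+O(\epsilon^3).
\]
Thus the last integral is non-negative. By~\eqref{eq:radial} and the assumption, $\Omega(w_a,\bar{w_a},\dot\gamma,\bar{\dot\gamma})\ge c|\phi|^2$, and the stated inequality follows.
\end{proof}

\begin{theorem}\label{thm:myers}
Let $(M,g)$ be a complete Hermitian manifold of dimension $n$. Consider the condition
\begin{equation}\label{eq:positive}
\Omega(\xi,\bar\xi,\eta,\bar\eta)\ge c\,|g(\xi,\bar\eta)|^2\quad\text{for all }\xi,\eta.
\end{equation}
\begin{enumerate}
\item If~\eqref{eq:positive} holds on $M$ with a constant $c>0$, then $M$ is compact and $\diam M\le n\pi/\sqrt{2c}$.
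\item If~\eqref{eq:positive} holds outside a compact set with $c=c_0\dist(x_0,\cdot)^{-2}$, where $c_0>1/8$, then $M$ is compact.
\end{enumerate}
\end{theorem}

\begin{proof}
(i) Let $0<L<\diam M$ and take a minimizing geodesic of length greater than $L$. Let $\mc V$ be spanned by $\sin(k\pi t/L)$, $k=1,\dots,n$. Every $\phi\in\mc V$ satisfies $\int|\dot\phi|^2\le(n\pi/L)^2\int|\phi|^2$. Proposition~\ref{prop:index} gives $(n\pi/L)^2\ge2c$. This proves the bound, and compactness follows from completeness.

(ii) If $M$ is not compact, there is a ray $\gamma\colon[0,\infty)\to M$ starting at $x_0$. Apply Proposition~\ref{prop:index} to its segment $[t_0,t_0e^\ell]$, where $t_0$ is large and $\ell>0$. Let $\mc V$ consist of the functions $\phi(t)=\sqrt t\,\psi(\log(t/t_0))$, where $\psi(\theta)$ lies in the span of $\sin(k\pi\theta/\ell)$, $k=1,\dots,n$. Then
\[
\int|\dot\phi|^2dt=\int_0^\ell\bigl(|\psi'|^2+\tfrac14|\psi|^2\bigr)d\theta,\qquad\int t^{-2}|\phi|^2dt=\int_0^\ell|\psi|^2d\theta.
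\]
Hence $(n\pi/\ell)^2+\frac14\ge2c_0$ for every $\ell$. This contradicts $c_0>1/8$.
\end{proof}

\begin{corollary}\label{cor:frankel}
Let $(M,g)$ be a complete Hermitian manifold such that $\Omega(\xi,\bar\xi,\eta,\bar\eta)\ge c|\xi|^2|\eta|^2$ for a constant $c>0$. Then $\diam M\le n\pi/\sqrt{2c}$ and $M$ is biholomorphic to $\mathbb P^n$.
\end{corollary}

\begin{proof}
The assumption implies~\eqref{eq:positive}, so $M$ is compact and the diameter bound holds. The anticanonical bundle is positive, so $M$ is projective by Kodaira's theorem. The tangent bundle is Griffiths positive and therefore ample. By Mori's theorem~\cite{mo}, a projective manifold with ample tangent bundle is a projective space.
\end{proof}

If $g$ is K\"ahler, then $w_{\dot\phi}=\phi\dot\gamma$ and the $n-1$ conditions in the proof of Proposition~\ref{prop:index} hold automatically. One then recovers Tsukamoto's bound $\pi/\sqrt{2c}$ from~\cite{tsu}.

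\begin{problem}
Can the factor $n$ in Theorem~\ref{thm:myers}\,(i) be removed for non-K\"ahler metrics?
\end{problem}

\begin{example}
The product of the Fubini--Study metrics $(1+|z|^2)^{-2}|dz|^2$ on $(\mathbb P^1)^n$ has $\Omega(\xi,\bar\xi,\eta,\bar\eta)=2\sum|\xi^i|^2|\eta^i|^2$ in a unitary frame adapted to the factors. It satisfies~\eqref{eq:positive} with $c=2/n$, and its diameter is $\pi\sqrt n/2=\pi/\sqrt{2c}$. So for $n\ge2$ condition~\eqref{eq:positive} is strictly weaker than the assumption of Corollary~\ref{cor:frankel}, and for $n=1$ the diameter bound is attained. On a paraboloid of revolution the Gauss curvature is asymptotic to $1/(4r^2)$, where $r$ is the distance from the vertex. Hence the constant $1/8$ in Theorem~\ref{thm:myers}\,(ii) cannot be lowered.
\end{example}

\end{document}
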